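\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\BR{\mathbb{R}}
\newcommand\BZ{\mathbb{Z}}
\newcommand\cE{\mathcal{E}}
\newcommand\cI{\mathcal{I}}
\newcommand\cP{\mathcal{P}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cU{\mathcal{U}}
\newcommand\One{\mathbf{1}}
\newcommand\wrt{\,\mathrm{d}}
\newcommand\supp{\operatorname{supp}}
\newcommand\norm[2]{\Vert #1\Vert_{#2}}
\newcommand\opnorm[2]{|\!|\!| #1 |\!|\!|_{#2}}

\begin{document}

\title[Singular integrals on groups]{Singular integrals of H\"ormander type\\ on locally compact groups}
\author{Claude}
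\date{Autonomous unpublished manuscript}

\begin{abstract}
Denote by $G$ a second countable locally compact group, endowed with a left invariant distance and a right Haar measure. We prove that an operator bounded on $L^2(G)$ is of weak type $(1,1)$ if its convolution kernel satisfies H\"ormander's integral condition and has bounded mass on dyadic annuli. No assumption is made on the geometry of $G$, and the constant in the estimate is absolute. An isoperimetric argument shows that the condition on annuli is redundant for word distances on finitely generated groups and for geodesic distances on noncompact unimodular groups. Thus H\"ormander's theorem holds in its original form on all these groups; on $\BR^n$ it holds with a constant independent of $n$ and of the norm. The group structure cannot be dispensed with: we construct a measure on the line and an operator which satisfies both kernel conditions, in both variables, and is bounded on $L^p$ only for $p=2$.
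\end{abstract}

\maketitle

\section{Introduction}

Denote by $G$ a second countable locally compact group, by $\mu$ a right Haar measure on $G$, and by $d$ a left invariant distance which induces the topology of $G$. We write $|x|$ for the distance of $x$ from the identity $e$.

Singular integrals on $(G,d,\mu)$ have been studied under a variety of geometric assumptions. The theory covers groups on which $\mu$ is doubling \cite{Ho,BCP,KV,CW} and several classes of Lie groups of exponential growth \cite{HS,V,MOV,He,DLMV,BL}. Related work concerns nondoubling measures of polynomial growth \cite{NTV,To} and the infinite dimensional torus \cite{FR,KRR}.

We recall the model result, due to L.~H\"ormander \cite{Ho}. Suppose that $G=\BR^n$, and that $\cT$ is a bounded operator on $L^2(\mu)$, given away from the diagonal by convolution with a function $K$. If
\begin{equation}\label{f: H intro}
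H_K:=\sup_{y\in G}\int_{|x|>2|y|}|K(y^{-1}x)-K(x)|\wrt\mu(x)<\infty,
\end{equation}
then $\cT$ is of weak type $(1,1)$. This condition makes sense on every group (a modular factor is needed if $G$ is not unimodular; see Section~\ref{s: Notation}). So does the size condition which often accompanies it, namely
\begin{equation}\label{f: S intro}
S_K:=\sup_{r>0}\int_{r<|x|\leq 2r}|K(x)|\wrt\mu(x)<\infty.
\end{equation}
The problem we address is whether the conclusion, too, holds on every group.

The known positive answers are of two kinds. Those of the first kind rest on a family of sets which may be enlarged, by a fixed fraction of their diameter, at the price of a fixed factor in measure. In the doubling case balls will do. W.~Hebisch and T.~Steger \cite{HS} isolated what is needed under the name of Calder\'on--Zygmund property, and verified it on the $ax+b$ groups. Hebisch \cite{He} then proved it for all connected amenable Lie groups with a control distance.

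An answer of the second kind is due to A.~Carbonaro, G.~Mauceri and S.~Meda \cite[Section~4]{CMM}. They considered homogeneous trees and unimodular Lie groups with spectral gap. There Cheeger's isoperimetric inequality turns a condition of H\"ormander type into the integrability of $K$ at infinity, so that only a local singular integral remains.

To our knowledge the problem has remained open beyond these two situations. It was unsolved, for instance, for general finitely generated amenable groups, and for the infinite dimensional torus, on which no compatible distance is doubling (see \cite{KRR}).

Our main result, Theorem~\ref{t: main}, solves it. We prove that, for every $G$ and every $d$,
\begin{equation}\label{f: main intro}
\mu\bigl(\{|\cT f|>\lambda\}\bigr)\leq 350\,\max\bigl(\opnorm{\cT}{2},H_K,S_K\bigr)\,\frac{\norm{f}{1}}{\lambda}\qquad\forall\lambda>0.
\end{equation}

The proof starts from the idea of \cite{CMM} that isoperimetry converts smoothness of a kernel into smallness, and reads it backwards. If $K$ is smooth and is \emph{not} small on an annulus, then isoperimetry fails there, and $|K|$ is a witness of the failure. More precisely, the normalised restriction of $|K|$ to that annulus is an almost invariant probability measure. We therefore divide $G$ into annuli on which $|K|$ has a fixed large mass, and use the resulting measures in place of balls. The geometry needed for a Calder\'on--Zygmund decomposition is supplied by the kernel itself, at exactly the scales where it is needed.

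Some further ingredients are borrowed. We arrange these measures into a reverse martingale, as in G.-C.~Rota's dilation \cite{Ro}; their mutual almost invariance is akin to the temperedness condition in \cite{L}. The good part of the decomposition is only in $L^2$, as in \cite{Gu,LMP}. The displaced mass is controlled through an inequality of Cotlar type for the transposed operator, a device that we take from \cite{NTV}.

In Section~\ref{s: Isoperimetry} we use the idea of \cite{CMM} in the forward direction, one scale at a time. We show that \eqref{f: S intro} follows from \eqref{f: H intro} if $d$ is a word distance on a finitely generated group, or a geodesic distance on a noncompact unimodular group. In the latter case $S_K\leq 488\,H_K$. In particular, H\"ormander's theorem holds on all finite dimensional normed spaces and on all stratified groups with one and the same constant. Estimates with good dependence on the dimension are known for more special operators: see \cite{J} for homogeneous kernels, and \cite{OSS,BHV} for Riesz transforms and other operators attached to a Markov generator. Our bound involves $H_K$, and we do not claim that it recovers the results of the last two papers. For compact or nonunimodular groups we keep \eqref{f: S intro} as a hypothesis.

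We also show that, if $G$ is noncompact and balls are compact, then operators as above whose kernel is not integrable at infinity exist if and only if $G$ is amenable. So \eqref{f: main intro} has global content on every such amenable group.

Since \eqref{f: main intro} involves no geometry, one might expect it to hold on every measured metric space. In Section~\ref{s: Line} we prove that it fails already for a measure on the real line, and that even $L^p$ boundedness may fail for all $p\neq2$. This contrasts with the positive results of \cite{NTV,To}, where the size of the kernel is controlled pointwise. The building block of the example is a discrete model of another discovery of \cite{CMM}: for the imaginary powers of the Ornstein--Uhlenbeck operator, the kernel has unbounded mass on the side where the Gauss measure increases.

Throughout, the letter $C$ stands for an absolute constant, not necessarily the same at each occurrence.

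\section{Notation and background information}\label{s: Notation}

All sets and functions are Borel, and $B(x,r)$ is the closed ball with centre $x$ and radius $r$. Note that $d(x,y)=|x^{-1}y|$, $|x^{-1}|=|x|$ and $|xy|\leq|x|+|y|$. We write $\norm{f}{p}$ for norms in $L^p(\mu)$, $\opnorm{\cT}{p}$ for operator norms, and $\langle f,h\rangle$ for $\int fh\wrt\mu$. The transpose of $\cT$ with respect to this pairing is $\cT^t$.

If $\sigma$ is a finite measure on $G$, then $\norm{\sigma}{}$ is its total variation and $\check\sigma$ is its image under inversion. We set
$$
f*\sigma(x)=\int_G f(xy^{-1})\wrt\sigma(y),\qquad\hbox{so that}\qquad h*\check\sigma(z)=\int_G h(zy)\wrt\sigma(y).
$$
Then $(f*\sigma)*\tau=f*(\sigma*\tau)$. Since $\mu$ is right invariant, $f*\sigma$ is the density of the measure $(f\mu)*\sigma$, and
$$
\norm{f*\sigma}{p}\leq\norm{f}{p}\,\norm{\sigma}{},\qquad \langle f*\sigma,h\rangle=\langle f,h*\check\sigma\rangle.
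$$
The modular function $\Delta$ is defined by $\int h(zy)\wrt\mu(y)=\Delta(z)\int h\wrt\mu$.

\begin{definition}
Suppose that $K$ is locally integrable on $G\setminus\{e\}$, and set $K(e)=0$ and $k(x,z)=\Delta(z)\,K(z^{-1}x)$. A bounded operator $\cT$ on $L^2(\mu)$ has \emph{convolution kernel} $K$ if, whenever $f$ is bounded and has compact support,
$$
\cT f(x)=\int_G k(x,z)\,f(z)\wrt\mu(z)\qquad\hbox{for almost all } x\notin\supp f.
$$
\end{definition}

We denote by $\nu$ the measure $|K|\,\mu$. The function $|k(\cdot,z)|$ is the density of $\delta_z*\nu$. By Fubini's theorem, if $h$ is bounded and has compact support, then
\begin{equation}\label{f: transpose}
\cT^th(z)=\int_G h(x)\,k(x,z)\wrt\mu(x)=\int_G h(zy)\,K(y)\wrt\mu(y)
\end{equation}
for almost all $z$ outside $\supp h$.

\begin{definition}
The \emph{size constant} $S_K$ is defined by \eqref{f: S intro}, and the \emph{H\"ormander constant} by
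\begin{equation}\label{f: H}
H_K=\sup_{z,z'\in G}\int_{d(x,z)>2d(z,z')}|k(x,z')-k(x,z)|\wrt\mu(x).
\end{equation}
\end{definition}

By left invariance we may take $z=e$ in \eqref{f: H}. Hence this definition agrees with \eqref{f: H intro} when $G$ is unimodular.

The following lemma bounds $\cT^th$ on a set in terms of the boundary of that set, as measured by $\nu$.

\begin{lemma}\label{l: set}
Suppose that $\cT$ has convolution kernel $K$, that $h$ has compact support and $|h|\leq1$, and that $\mu(F)<\infty$. If $d(z,x)\leq R$ whenever $z\in F$ and $h(x)\neq0$, then
$$
\int_F|\cT^th|\wrt\mu\leq\opnorm{\cT}{2}\,\mu(F)+\int_{|y|\leq R}\mu\bigl(\{z\in F: zy\notin F\}\bigr)\wrt\nu(y).
$$
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, the integral of $|\cT^t(h\One_F)|$ over $F$ is at most $\opnorm{\cT}{2}\,\mu(F)$. Suppose that $Q$ is a compact subset of $(\supp h)\setminus F$. Then \eqref{f: transpose} applies to $h\One_Q$ at almost all points of $F$. By Tonelli's theorem, the integral of $|\cT^t(h\One_Q)|$ over $F$ is at most the last term in the statement. Since $\mu$ is regular, we may choose a sequence of such sets $Q$ along which $h\One_Q$ tends to $h\One_{G\setminus F}$ in $L^2(\mu)$, and the lemma follows.
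\end{proof}

\section{Estimates of weak type}\label{s: Weak type}

In the lemmas of this section $\cT$ has convolution kernel $K$, and we assume that
\begin{equation}\label{f: normalisation}
\max\bigl(\opnorm{\cT}{2},H_K,S_K\bigr)\leq1.
\end{equation}

We define a nondecreasing sequence $\{r_j\}_{j\in\BZ}$ in $[0,\infty]$, starting from $r_0=1$. Suppose that $j\geq0$ and that $r_j$ has been defined and is finite. If $\nu(\{|x|>r_j\})>40$, then $r_{j+1}$ is the least number of the form $2^ir_j$ such that $\nu(\{r_j<|x|\leq r_{j+1}\})\geq40$. Otherwise we set $r_l=\infty$ for all $l>j$. Suppose now that $j\leq0$ and that $r_j$ has been defined and is positive. If $\nu(\{|x|\leq r_j\})>40$, then $r_{j-1}$ is the largest number of the form $2^{-i}r_j$ such that $\nu(\{r_{j-1}<|x|\leq r_j\})\geq40$. Otherwise we set $r_l=0$ for all $l<j$. Write
$$
A_j=\{x:r_{j-1}<|x|\leq r_j\}\qquad\hbox{and}\qquad J=\{j\in\BZ: r_{j-1}>0,\ r_j<\infty\}.
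$$
The sets $A_j$ partition $G\setminus\{e\}$, and $J$ is an interval of integers, possibly empty. Since $S_K\leq1$,
\begin{equation}\label{f: mass}
\nu(A_j)\leq41\qquad\forall j\in\BZ.
\end{equation}
If $j$ is in $J$, then $\nu(A_j)\geq40$, whence $r_j\geq2^{40}\,r_{j-1}$. For such $j$ we define the probability measure
$$
\varphi_j=\nu(A_j)^{-1}\,\One_{A_j}\,\nu.
$$
The next lemma is the backward reading of the isoperimetric argument of \cite{CMM}.

\begin{lemma}\label{l: invariance}
Suppose that $j$ is in $J$, and that $\sigma$ is a finite measure carried by $B(e,4r_{j-1})$ with $\sigma(G)=0$. Then $\norm{\sigma*\varphi_j}{}\leq\norm{\sigma}{}/4$.
\end{lemma}

\begin{proof}
Since $\sigma*\varphi_j=\int(\delta_y*\varphi_j-\varphi_j)\wrt\sigma(y)$, it suffices to prove that $\norm{\delta_y*\varphi_j-\varphi_j}{}\leq1/4$ when $|y|\leq4r_{j-1}$. Set $\nu_j=\One_{A_j}\nu$ and $A'=\{8r_{j-1}<|x|\leq r_j/2\}$.

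If $x$ is in $A'$, then $|x|>2|y|$, and both $x$ and $y^{-1}x$ are in $A_j$. Hence on $A'$ the measures $\nu_j$ and $\delta_y*\nu_j$ have densities $|k(\cdot,e)|$ and $|k(\cdot,y)|$, and the variation of their difference on $A'$ is at most $H_K\leq1$. The set $A_j\setminus A'$ consists of four dyadic annuli, so that $\nu_j(G\setminus A')\leq4$. Thus the positive part of $\nu_j-\delta_y*\nu_j$ has mass at most $5$. The negative part has the same mass. Therefore $\norm{\nu_j-\delta_y*\nu_j}{}\leq10$, and we divide by $\nu(A_j)\geq40$.
\end{proof}

Convolution products of the $\varphi_j$ are almost invariant with an error that decays geometrically.

\begin{lemma}\label{l: products}
There exist absolutely continuous probability measures $V_j$, $j\in J$, with the following properties:
\begin{enumerate}
\item[(i)] $V_j$ is carried by $B(e,2r_j)$;
\item[(ii)] $V_{j+1}=V_j*\varphi_{j+1}$ if $j$ and $j+1$ are in $J$;
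\item[(iii)] $\norm{\delta_y*V_j-V_j}{}\leq2\cdot4^{i-j}$ if $i\leq j$ and $|y|\leq2r_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m\leq j$ in $J$ set $V_{m,j}=\varphi_m*\cdots*\varphi_j$, and set $V_{m,m-1}=\delta_e$. The measure $V_{m,j}$ is absolutely continuous and is carried by $B(e,2r_j)$. Suppose that $m-1\leq i\leq j$ and $|y|\leq2r_i$. For $i\leq l<j$, the measure $\delta_y*V_{m,l}-V_{m,l}$ has mass zero and is carried by $B(e,4r_l)$. By $j-i$ applications of Lemma~\ref{l: invariance},
\begin{equation}\label{f: products}
\norm{\delta_y*V_{m,j}-V_{m,j}}{}\leq2\cdot4^{i-j}.
\end{equation}

If $J$ has a least element $m$, then we set $V_j=V_{m,j}$. In this case $r_i=0$ for $i<m-1$, so that (iii) holds for all $i\leq j$. If $J$ is unbounded below, then we take $i=m-1$ in \eqref{f: products} and integrate in $y$ against $\varphi_{m-1}$. This gives $\norm{V_{m-1,j}-V_{m,j}}{}\leq2\cdot4^{m-1-j}$. Hence $V_{m,j}$ converges in norm as $m$ tends to $-\infty$, and the limit $V_j$ has the stated properties.
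\end{proof}

Our next lemma is an inequality of Cotlar type. It replaces the usual combination of the $L^2$ bound with the doubling property.

\begin{lemma}\label{l: Cotlar}
Suppose that $h$ has compact support and $|h|\leq1$. For $j$ in $J$ and $z$ in $G$, set
$$
c_j(z)=\int_{|y|>8r_j}h(zy)\,K(y)\wrt\mu(y).
$$
Then the integral defining $(\cT^th)*V_j(x)$ converges absolutely for every $x$ in $B(z,2r_j)$, and
$$
\bigl|(\cT^th)*V_j(x)-c_j(z)\bigr|\leq61.
$$
\end{lemma}

\begin{proof}
The probability measure $\delta_x*\check V_j$ has a density $\psi$ which vanishes outside $B(z,4r_j)$, and $u*V_j(x)=\int u\,\psi\wrt\mu$ for every $u$. Write $h=h_1+h_2$, where $h_1=h\,\One_{B(z,8r_j)}$. By \eqref{f: transpose} and \eqref{f: H},
$$
|\cT^th_2(z')-c_j(z)|\leq H_K\leq1\qquad\hbox{for almost all } z'\in B(z,4r_j).
$$
It remains to show that $\int|\cT^th_1|\,\psi\wrt\mu\leq60$.

We apply Lemma~\ref{l: set} to $h_1$ and to the sets $F_t=\{\psi>t\}$, with $R=12r_j$, and integrate over $t>0$. We have $\int_0^\infty\mu(F_t)\wrt t=1$. Moreover $\psi(\cdot\,y)$ is the density of $\delta_x*\check V_j*\delta_{y^{-1}}$, so that
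$$
\begin{aligned}
\int_0^\infty\mu\bigl(\{z'\in F_t:z'y\notin F_t\}\bigr)\wrt t
&=\int_G\bigl(\psi(z')-\psi(z'y)\bigr)_+\wrt\mu(z')\\
&=\tfrac12\,\norm{\delta_y*V_j-V_j}{}.
\end{aligned}
$$
The last quantity is at most $1$. By Lemma~\ref{l: products}~(iii), it is at most $4^{i-j}$ if $y$ is in $A_i$ and $i\leq j$. Therefore, by \eqref{f: mass},
$$
\int_G|\cT^th_1|\,\psi\wrt\mu\leq1+41\sum_{i\leq j}4^{i-j}+\nu\bigl(\{r_j<|y|\leq16r_j\}\bigr)\leq60.\qedhere
$$
\end{proof}

The two estimates below are martingale inequalities in disguise. The first is Doob's, and the second is of the kind used in \cite{Gu,LMP}. We give direct proofs.

\begin{lemma}\label{l: martingale}
Suppose that $f$ is nonnegative, bounded and integrable, and that $\lambda>0$. For $j$ in $J$ set $\Omega_j=\{f*V_j>\lambda\}$. Then
\begin{enumerate}
\item[(i)] the set $\bigcup_{j\in J}\{\One_{\Omega_j}*\check V_j>1/4\}$ has measure at most $4\norm{f}{1}/\lambda$;
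\item[(ii)] if $m\leq N$ are in $J$, if $f_m,\ldots,f_N$ are nonnegative functions with sum at most $2f$, and if $b_j=\One_{G\setminus\Omega_j}\,(f_j*V_j)$, then
$$
\Bigl\Vert\sum_{j=m}^Nb_j*\check V_j\Bigr\Vert_2^2\leq4\lambda\sum_{j=m}^N\norm{b_j}{1}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
To prove (i), fix $m\leq N$ in $J$ and define
$$
a_N=\One_{\Omega_N},\qquad a_j=\max\bigl(\One_{\Omega_j},\,a_{j+1}*\check\varphi_{j+1}\bigr)\quad(m\leq j<N).
$$
These functions are integrable and take values in $[0,1]$. The difference $a_j-a_{j+1}*\check\varphi_{j+1}$ is nonnegative and vanishes outside $\Omega_j$. Hence, by Lemma~\ref{l: products}~(ii),
$$
\langle a_j,f*V_j-\lambda\rangle\geq\langle a_{j+1}*\check\varphi_{j+1},f*V_j-\lambda\rangle=\langle a_{j+1},f*V_{j+1}-\lambda\rangle.
$$
Since $\langle a_N,f*V_N-\lambda\rangle\geq0$, we obtain $\lambda\norm{a_m}{1}\leq\langle a_m,f*V_m\rangle\leq\norm{f}{1}$. Next, $\check V_{j+1}=\check\varphi_{j+1}*\check V_j$, so that $a_j*\check V_j\geq a_{j+1}*\check V_{j+1}$. Consequently
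$$
\One_{\Omega_j}*\check V_j\leq a_m*\check V_m\qquad(m\leq j\leq N).
$$
The right hand side has integral at most $\norm{f}{1}/\lambda$. We apply Chebyshev's inequality and let the interval $[m,N]$ exhaust $J$.

We turn to (ii). The functions $b_j$ are bounded and integrable. Define $s_{N+1}=0$, $s_N=b_N$ and $s_j=b_j+s_{j+1}*\check\varphi_{j+1}$ for $m\leq j<N$. The sum to be estimated equals $s_m*\check V_m$. From $s_j^2\leq(s_j-b_j)^2+2b_js_j$ we get $\norm{s_j}{2}^2\leq\norm{s_{j+1}}{2}^2+2\langle b_j,s_j\rangle$. Summing over $j$ and expanding $s_j$, we find that
$$
\norm{s_m}{2}^2\leq2\sum_{l=m}^N\Bigl\langle\sum_{j=m}^lb_j*\varphi_{j+1}*\cdots*\varphi_l,\ b_l\Bigr\rangle,
$$
where the term with $j=l$ is $b_l$. The inner sum is at most $\sum_jf_j*V_l\leq2f*V_l$. This is at most $2\lambda$ wherever $b_l$ is nonzero, and (ii) follows.
\end{proof}

\begin{theorem}\label{t: main}
Suppose that $G$ is a second countable locally compact group, $d$ a left invariant distance inducing its topology and $\mu$ a right Haar measure. Suppose that $\cT$ is bounded on $L^2(\mu)$ and has a convolution kernel $K$ with $H_K$ and $S_K$ finite. Then \eqref{f: main intro} holds for every $f$ in $L^1(\mu)\cap L^2(\mu)$. Consequently $\cT$ extends to an operator of weak type $(1,1)$, and to a bounded operator on $L^p(\mu)$ for $1<p\leq2$.
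\end{theorem}

\begin{proof}
The last assertion follows from the first by density and Marcinkiewicz interpolation. By homogeneity we may assume \eqref{f: normalisation}. Fix $\lambda>0$ and a nonzero $f$ in $L^1(\mu)\cap L^2(\mu)$.

Since $\mu$ is regular, there is a compact subset $Z$ of $\{|f|>\lambda\}$, on which $f$ is bounded, such that the functions $f''=f\One_Z$ and $f'=f-f''$ satisfy
$$
\norm{f'}{2}^2\leq2\lambda\,\norm{f}{1}.
$$
Choose an open set $O$ containing $Z$ with $\mu(O)\leq2\norm{f}{1}/\lambda$. For $j$ in $J$ set $\Omega_j=\{|f''|*V_j>\lambda\}$ and $q_j=\One_{\Omega_j}*\check V_j$, and define
$$
E=O\cup\bigcup_{j\in J}\{q_j>1/4\}.
$$
By Lemma~\ref{l: martingale}~(i), $\mu(E)\leq6\norm{f}{1}/\lambda$. We may assume that $E\neq G$, for otherwise there is nothing to prove.

The function $\rho(z)=d(z,G\setminus E)$ is continuous, and it is positive on $Z$. Hence the sets
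$$
Z_j=\{z\in Z:r_{j-2}<\rho(z)\leq r_{j-1}\},\qquad j\in\BZ,
$$
partition $Z$, and only finitely many of them are nonempty. Suppose that $j$ is in $J$ and $z$ is in $Z_j$. There exists $y$ with $|y|\leq2r_{j-1}$ such that $zy$ is not in $E$. Now $q_j(z)=V_j(z^{-1}\Omega_j)$ and $q_j(zy)=(\delta_y*V_j)(z^{-1}\Omega_j)$. Thus, by Lemma~\ref{l: products}~(iii),
$$
q_j(z)\leq q_j(zy)+\tfrac12\,\norm{\delta_y*V_j-V_j}{}\leq\tfrac14+\tfrac14=\tfrac12.
$$
We may therefore define the probability measure
$$
\pi_z=\bigl(1-q_j(z)\bigr)^{-1}\,\One_{G\setminus\Omega_j}\,(\delta_z*V_j),
$$
which is carried by $B(z,2r_j)$. Set $f_j=f/(1-q_j)$ on $Z_j$ and $f_j=0$ elsewhere, and define
$$
g=\sum_{j\in J}\bigl[\One_{G\setminus\Omega_j}\,(f_j*V_j)\bigr]*\check V_j.
$$
In words, the mass of $f$ at $z$ is first spread according to $\pi_z$, and then smoothed by $\check V_j$. We have $\sum_j|f_j|\leq2|f''|$, and
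$$
\norm{\One_{G\setminus\Omega_j}\,(|f_j|*V_j)}{1}=\langle|f_j|,1-q_j\rangle=\int_{Z_j}|f|\wrt\mu.
$$
Lemma~\ref{l: martingale}~(ii), applied to the functions $|f_j|$, gives $\norm{g}{2}^2\leq4\lambda\norm{f}{1}$. Hence
\begin{equation}\label{f: good}
\norm{f'+g}{2}^2\leq12\,\lambda\,\norm{f}{1}.
\end{equation}

We claim that
\begin{equation}\label{f: bad}
\int_{G\setminus E}|\cT(f''-g)|\wrt\mu\leq146\,\norm{f}{1}.
\end{equation}
To prove this, take $h$ with $|h|\leq1$ and with compact support contained in $G\setminus E$, and set $u=\cT^th$. By Fubini's theorem,
\begin{equation}\label{f: pairing}
\langle\cT(f''-g),h\rangle=\sum_{j\notin J}\int_{Z_j}f\,u\wrt\mu+\sum_{j\in J}\int_{Z_j}f(z)\Bigl[u(z)-\int_Gu*V_j\wrt\pi_z\Bigr]\wrt\mu(z).
\end{equation}
The integrals converge absolutely, because $|u|*V_j$ and $|f_j|*V_j$ are in $L^2(\mu)$. The support of $h$ is disjoint from $Z$, so that $u(z)$ is given by \eqref{f: transpose} for almost all $z$ in $Z$. Furthermore, if $z$ is in $Z_j$, then $h(zy)=0$ whenever $|y|\leq r_{j-2}$.

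Suppose that $j$ is not in $J$ and $Z_j$ is nonempty. Then $r_{j-1}>0$, so that $r_j=\infty$. By \eqref{f: mass}, $|u|\leq\nu(A_{j-1}\cup A_j)\leq82$ almost everywhere on $Z_j$.

Suppose now that $j$ is in $J$. For almost all $z$ in $Z_j$, in the notation of Lemma~\ref{l: Cotlar},
$$
|u(z)-c_j(z)|\leq\nu\bigl(\{r_{j-2}<|y|\leq8r_j\}\bigr)\leq85.
$$
By that lemma, $|u*V_j-c_j(z)|\leq61$ on the ball which carries $\pi_z$. So the bracket in \eqref{f: pairing} has modulus at most $146$. Taking the supremum over $h$, we obtain \eqref{f: bad}.

Finally, $\cT f=\cT(f'+g)+\cT(f''-g)$. By \eqref{f: good}, \eqref{f: bad} and Chebyshev's inequality at height $\lambda/2$,
$$
\mu\bigl(\{|\cT f|>\lambda\}\bigr)\leq(6+48+292)\,\frac{\norm{f}{1}}{\lambda}.\qedhere
$$
\end{proof}

If the kernel of $\cT^t$ also satisfies H\"ormander's condition, then by duality $\cT$ is bounded on $L^p(\mu)$ for all $p$ in $(1,\infty)$. The number $2$ in \eqref{f: H} may be replaced by any $\beta>2$, at the price of replacing $S_K$ by $\lceil\log_2\beta\rceil\,S_K$ in \eqref{f: main intro}. To see this, apply the theorem to the distance $d^{1/\log_2\beta}$.

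\section{Isoperimetry and the size of kernels}\label{s: Isoperimetry}

For a general distance the size condition cannot be omitted. Indeed, if $G=\BZ$ and all pairs of distinct points are at distance $1$, then $H_K=0$ for every $K$. We show next that it is a consequence of H\"ormander's condition for the usual distances on noncompact unimodular groups.

\subsection{Geodesic distances and word distances}

We call $d$ \emph{geodesic} if any two points are joined by an isometric copy of an interval. Left invariant Riemannian and Carnot--Carath\'eodory distances on connected Lie groups are examples. By the Hopf--Rinow theorem, a geodesic distance on a noncompact group is unbounded.

The following isoperimetric inequality on annuli plays the role that Cheeger's inequality has in \cite{CMM}. As in \cite{CS}, the proof consists in pushing a set off itself by translations.

\begin{lemma}\label{l: annuli}
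Suppose that $G$ is noncompact and unimodular, and that $d$ is either geodesic or the word distance of a finite generating set. Suppose that $v:G\to[0,\infty)$ is integrable outside some ball, and that
$$
\int_{|x|>2|y|}|v(yx)-v(x)|\wrt\mu(x)\leq H\qquad\forall y\in G.
$$
Denote by $\Phi(r)$ the integral of $v$ over $\{r<|x|\leq2r\}$. Then $\Phi(r)\leq488\,H$ for every $r>0$ in the first case, and for every positive multiple $r$ of $4$ in the second.
\end{lemma}

\begin{proof}
Take a geodesic segment of length $76r$, translate it so that its midpoint is $e$, and mark points along it at intervals of length $r/4$. Their inverses $y_j$, $|j|\leq152$, satisfy
$$
y_0=e\qquad\hbox{and}\qquad|y_jy_i^{-1}|=|j-i|\,r/4.
$$
Set $D=\{r<|x|\leq2r\}$. We claim that, if $x$ is in $D$, then $|y_jx|>r/2$ either for all $j\geq0$ or for all $j\leq0$. Otherwise there are $i<0<j$ such that $|y_ix|$ and $|y_jx|$ are at most $r/2$. Since $|x|>r$, both $|y_i|$ and $|y_j|$ exceed $r/2$, so that $|y_jy_i^{-1}|=|y_j|+|y_i|>r$. But $|y_jy_i^{-1}|=|(y_jx)(y_ix)^{-1}|\leq r$, a contradiction.

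Denote by $D_+$ the set of points of $D$ for which the first alternative holds. For $j\geq0$, every point of $y_jD_+$ has length greater than $r/2=2|y_{j+1}y_j^{-1}|$. Since $\mu$ is left invariant, the hypothesis gives
$$
\int_{D_+}|v(y_{j+1}x)-v(y_jx)|\wrt\mu(x)\leq H,
$$
and therefore
$$
\int_{D_+}v\wrt\mu\leq\int_{y_jD_+}v\wrt\mu+jH.
$$
The points of $y_jD_+$ have length between $jr/4-2r$ and $jr/4+2r$. Thus the four sets corresponding to $j=92,112,132,152$ are disjoint subsets of $\{20r<|x|\leq40r\}$. Adding the four inequalities, we get
$$
4\int_{D_+}v\wrt\mu\leq\Phi(20r)+488\,H.
$$
Using negative indices we obtain the same bound for $D\setminus D_+$. Hence
$$
\Phi(r)\leq\tfrac12\,\Phi(20r)+244\,H.
$$
We iterate this inequality. The conclusion follows because $\Phi$ tends to $0$ at infinity.
\end{proof}

\begin{theorem}\label{t: size}
Suppose that $\cT$ is bounded on $L^2(\mu)$ and has a convolution kernel $K$ with $H_K$ finite.
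\begin{enumerate}
\item[(i)] If $G$ is noncompact and unimodular and $d$ is geodesic, then $S_K\leq488\,H_K$.
\item[(ii)] If $G$ is an infinite finitely generated group, $d$ a word distance and $\mu$ the counting measure, then
$$
S_K\leq976\,H_K+\mu\bigl(B(e,8)\bigr)^{1/2}\,\opnorm{\cT}{2}.
$$
\end{enumerate}
\end{theorem}

\begin{proof}
Following \cite[Section~3]{CMM}, we test $\cT$ on an atom without cancellation. Take a compact neighbourhood $W$ of $e$, contained in $B(e,R)$ say, and set $a=\One_W/\mu(W)$. Outside $W$, the function $\cT a$ is the mean of $k(\cdot,z)$ over $z$ in $W$. Hence
\begin{equation}\label{f: atom}
\int_{|x|>2R}|\cT a-K|\wrt\mu\leq H_K.
\end{equation}
For $t>0$ set $v_t=(|K|-t)_+$. Since
$$
v_t\leq|K-\cT a|+(|\cT a|-t)_+\leq|K-\cT a|+|\cT a|^2/(4t),
$$
the function $v_t$ is integrable outside $B(e,2R)$. The map $w\mapsto(|w|-t)_+$ is a contraction, so that Lemma~\ref{l: annuli} applies to $v_t$ with $H=H_K$. Letting $t$ decrease to $0$, we see that its conclusion holds for $|K|$. This proves (i).

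In case (ii), if $r\geq4$ and $r'=4\lfloor r/4\rfloor$, then $(r,2r]$ is contained in $(r',2r']\cup(2r',4r']$. If $r<4$, then the annulus is contained in $B(e,8)\setminus\{e\}$, where $K=\cT\One_{\{e\}}$, and we use the Cauchy--Schwarz inequality.
\end{proof}

Theorems~\ref{t: main} and \ref{t: size} combine to give H\"ormander's theorem in its original form.

\begin{corollary}
Suppose that $(G,d)$ is as in either part of Theorem~\ref{t: size}, and that $\cT$ is bounded on $L^2(\mu)$ and has a convolution kernel satisfying \eqref{f: H intro}. Then $\cT$ is of weak type $(1,1)$ and is bounded on $L^p(\mu)$ for $1<p\leq2$. In the geodesic case there is an absolute constant $C$ such that
$$
\lambda\,\mu\bigl(\{|\cT f|>\lambda\}\bigr)\leq C\,\bigl(\opnorm{\cT}{2}+H_K\bigr)\,\norm{f}{1}\qquad\forall\lambda>0.
$$
\end{corollary}

\subsection{Amenable groups}

We now determine when the operators in Theorem~\ref{t: main} can be singular at infinity. We use Reiter's criterion \cite[Thm~G.3.1]{BHVa}. It says that $G$ is amenable if and only if, for every compact set $Q$ and every $\varepsilon>0$, there is an absolutely continuous probability measure $\alpha$ such that $\norm{\delta_y*\alpha-\alpha}{}\leq\varepsilon$ for all $y$ in $Q$. By approximation, $\alpha$ may be taken with compact support.

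\begin{proposition}
Suppose that $G$ is noncompact and that closed balls are compact. Then $G$ is amenable if and only if there is a bounded operator on $L^2(\mu)$ whose convolution kernel $K$ has $H_K$ and $S_K$ finite and is not integrable on $\{|x|>1\}$. Such an operator is unbounded on $L^1(\mu)$.
\end{proposition}

\begin{proof}
The last assertion follows from \eqref{f: atom}, whose proof is valid on every group. If such an operator exists, then after normalisation the set $J$ of Section~\ref{s: Weak type} is unbounded above. By Lemma~\ref{l: products}~(iii), the measures $V_j$ verify Reiter's criterion.

Conversely, suppose that $G$ is amenable, and set $R_0=1$. Given $R_{j-1}$, choose $\alpha$ with compact support as in Reiter's criterion, with $Q=B(e,R_{j-1})$ and $\varepsilon=4^{-j}$. Set $\psi_j=\alpha*\delta_\xi*\check\alpha$. If $|\xi|$ is large enough, then $\psi_j$ is carried by $\{R_{j-1}<|x|\leq R_j\}$ for some $R_j\geq2R_{j-1}$. Moreover
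\begin{equation}\label{f: two sided}
\norm{\delta_y*\psi_j-\psi_j}{}\leq4^{-j},\qquad\norm{\psi_j*\delta_y-\psi_j}{}\leq4^{-j}\qquad\hbox{if }|y|\leq R_{j-1}.
\end{equation}
Set $\sigma_j=\psi_{2j-1}-\psi_{2j}$, and denote by $K$ the density of $\sum_{j\geq1}\sigma_j$. Then $K$ is not integrable on $\{|x|>1\}$, and $S_K\leq2$.

Given $y$, take the least $i\geq0$ such that $|y|\leq R_i$. If $j<i$, then $\psi_j$ and $\delta_y*\psi_j$ vanish on $\{|x|>2|y|\}$. If $j>i$, then \eqref{f: two sided} applies. The remaining term contributes at most $2$, so that $H_K\leq3$.

Finally, $\sigma_i$ has mass zero and is carried by $B(e,R_{2i})$. By \eqref{f: two sided}, the measures $\check\sigma_i*\sigma_j$ and $\sigma_j*\check\sigma_i$ have norm at most $10\cdot16^{-j}$ when $i<j$. By the Cotlar--Stein lemma \cite[VII.2]{St}, the series $\sum_jf*\sigma_j$ defines a bounded operator on $L^2(\mu)$, and its convolution kernel is $K$.
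\end{proof}

\section{Nondoubling measures on the line}\label{s: Line}

Suppose that $X$ is a locally finite subset of $\BR$, with the Euclidean distance, and that $\mu$ is a measure on $X$ which gives finite positive mass to each point. We describe an operator $\cS$ by its matrix, writing $\cS h(z)=\sum_xs(z,x)\,h(x)$, and we set
$$
\begin{aligned}
S(\cS)&=\sup_{z\in X,\ r>0}\ \sum_{r<|x-z|\leq2r}|s(z,x)|,\\
H(\cS)&=\sup_{z\neq z'}\ \sum_{|x-z|\geq2|z-z'|}|s(z,x)-s(z',x)|.
\end{aligned}
$$
The kernel of $\cS^t$ with respect to $\mu$ is $k(x,z)=s(z,x)/\mu(\{x\})$. Thus the finiteness of $S(\cS)$ and $H(\cS)$ means that $\cS^t$ satisfies the analogues of the kernel conditions in Theorem~\ref{t: main}. We denote by $[\cS]$ the largest of $S(\cS)$, $H(\cS)$ and $\sup_z|s(z,z)|$. This quantity is subadditive, and $[\cS]\leq2\,\opnorm{\cS}{\infty}$.

Fix a large integer $\ell$, and set
$$
y_*=\ell^2+2\ell,\qquad Y=\{0,1,\ldots,\ell^2\}\cup\{y_*\}.
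$$
Endow $Y$ with the probability $w$ for which $w(y)$ is proportional to $2^{-y}$. Note that $w(y)\leq2/3$ for all $y$, and that $\eta:=w(y_*)\leq2^{-\ell^2}$. Denote by $\cE$ the operator which maps a function on $Y$ to its mean, regarded as a constant function.

In \cite[Section~3]{CMM} the kernel of an imaginary power of the Ornstein--Uhlenbeck operator is bounded below by a multiple of $1/(z-x)$ on a long range of scales, on the side of $z$ where the measure is larger. The operator below imitates this.

\begin{lemma}\label{l: block}
There exist a number $\Lambda$ with $|\Lambda-\log\ell|\leq C$ and an operator $\cS$ on $(Y,w)$ such that
$$
\opnorm{\cS}{2}+[\cS]+[\cS^t]\leq C,\qquad\cE\cS=0,\qquad\cS1=\Lambda\,(\One_{\{y_*\}}-\eta).
$$
\end{lemma}

\begin{proof}
Define $\cS_0$ by the matrix
$$
s_0(z,x)=\begin{cases}1/(z-x)&\hbox{if }x<z-\sqrt z,\\-1/(z-x)&\hbox{if }z-\sqrt z\leq x<z,\\0&\hbox{if }x\geq z.\end{cases}
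$$
The entries with $z-x=t$ define an operator of norm at most $2^{-t/p}$ on $L^p(w)$. Hence $\opnorm{\cS_0}{1}\leq1$ and $\opnorm{\cS_0}{2}\leq3$. Also $S(\cS_0)\leq2$.

To estimate $H(\cS_0)$, set $a=|z-z'|\geq1$ and suppose that $|x-z|\geq2a$. If $x>z$, then both entries vanish. If $t=z-x\geq2a$, then their moduli differ by at most $2a/t^2$, and the sum of this over $t\geq2a$ is bounded. Their signs differ only if $x$ lies between $z-\sqrt z$ and $z'-\sqrt{z'}$. There are at most $3a$ such integers $x$, and each gives an additional contribution of at most $2/t\leq1/a$. Thus $[\cS_0]\leq C$.

If $z\leq\ell^2$, then
$$
|\cS_01(z)|=\Bigl|\sum_{1\leq t\leq z}\frac1t-2\sum_{1\leq t\leq\sqrt z}\frac1t\Bigr|\leq C.
$$
At $y_*$ the negative entries are absent, because the gap $2\ell$ exceeds $\sqrt{y_*}$. Therefore
$$
\Lambda:=\cS_01(y_*)=\sum_{t=2\ell}^{\ell^2+2\ell}\frac1t
$$
differs from $\log\ell$ by at most $C$. The function $b=\cS_01-\Lambda\One_{\{y_*\}}$ is bounded by $C$. Define
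$$
\cS=(\cI-\cE)(\cS_0-b\,\cE).
$$
The two identities in the statement hold by construction. The operator $\cS-\cS_0=-b\,\cE-\cE(\cS_0-b\,\cE)$ maps $L^1(w)$ to $L^\infty(w)$ with norm at most $C$. Hence it has norm at most $C$ on every $L^p(w)$. It follows that $\opnorm{\cS}{2}$, $[\cS]$ and $\opnorm{\cS}{1}$ are at most $C$. Finally, $[\cS^t]\leq2\,\opnorm{\cS^t}{\infty}=2\,\opnorm{\cS}{1}$.
\end{proof}

The function $\cS1$ is large only on a set of tiny measure. We amplify this set by taking products. For a positive integer $N$, endow $Y^N$ with the product measure, and define
$$
\cU=\sum_{m=1}^N\cU_m,\qquad\cU_m=\cI^{\otimes(m-1)}\otimes\cS\otimes\cE^{\otimes(N-m)}.
$$
Set $\theta=1/(10y_*)$, and identify $z$ in $Y^N$ with the point $\sum_m\theta^mz_m$ of $[0,1]$. If $x$ and $z$ agree in the first $m-1$ coordinates, then
\begin{equation}\label{f: embedding}
\bigl|\,\theta^{-m}\,|x-z|-|x_m-z_m|\,\bigr|\leq\frac{y_*\,\theta}{1-\theta}\leq\frac19.
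\end{equation}
In particular, the identification is one to one.

\begin{lemma}\label{l: tensor}
We have $H(\cU)\leq[\cS]$ and $S(\cU)\leq5\,[\cS]$. The same bounds hold with $\cU^t$ and $\cS^t$ in place of $\cU$ and $\cS$.
\end{lemma}

\begin{proof}
Since $\cU^t$ is built from $\cS^t$ as $\cU$ is from $\cS$, it suffices to prove the first assertion, using no special property of $\cS$. The matrix $u_j(z,x)$ of $\cU_j$ equals $s(z_j,x_j)\prod_{i>j}w(x_i)$ if $x$ and $z$ agree in the first $j-1$ coordinates, and vanishes otherwise.

Suppose that $z$ and $z'$ first differ in the coordinate $m$, and that $|x-z|\geq2|z-z'|$. If $j<m$, then $u_j(z,x)=u_j(z',x)$. The terms with $j\geq m$ vanish unless $x$ and $z$ agree in the first $m-1$ coordinates. In that case $|x_m-z_m|\geq2|z_m-z_m'|-1/3$ by \eqref{f: embedding}, and so $|x_m-z_m|\geq2|z_m-z'_m|$, both sides being integers. In particular $x_m$ differs from $z_m$ and from $z_m'$, so that the terms with $j>m$ vanish. Summing the term with $j=m$ over $x$, we obtain $H(\cU)\leq H(\cS)$.

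Next, consider the points $x$ with $r<|x-z|\leq2r$. By \eqref{f: embedding}, they all first differ from $z$ in the same coordinate $m$, and $|x_m-z_m|$ ranges in the union of two intervals of the form $(t,2t]$. The terms with $j>m$ vanish, and the term with $j=m$ contributes at most $2S(\cS)$. A term with $j<m$ contributes at most
$$
|s(z_j,z_j)|\prod_{j<i<m}w(z_i)\leq[\cS]\,(2/3)^{m-j-1}.
$$
Summing over $j$, we get $S(\cU)\leq5\,[\cS]$.
\end{proof}

\begin{theorem}
There exist a locally finite subset $X$ of $\BR$, a Radon measure $\mu$ on $X$ and a bounded operator $\cT$ on $L^2(\mu)$ with the following properties:
\begin{enumerate}
\item[(i)] $S(\cT)$, $H(\cT)$, $S(\cT^t)$ and $H(\cT^t)$ are finite;
\item[(ii)] $\cT$ is unbounded on $L^p(\mu)$ for every $p\neq2$, and is not of weak type $(1,1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\ell$ so large that $\Lambda\geq2$ and $\Lambda^2\eta\leq1$, and choose $N=\lfloor1/(\Lambda^2\eta)\rfloor$. Then $1/2\leq N\Lambda^2\eta\leq1$.

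The operators $\cP_m=\cI^{\otimes(m-1)}\otimes(\cI-\cE)\otimes\cE^{\otimes(N-m)}$ are mutually orthogonal projections, and $\cP_m\cU_m=\cU_m$ because $\cE\cS=0$. Write $\cS=\cS(\cI-\cE)+\cS\cE$, and note that $\opnorm{\cS\cE}{2}=\norm{\cS1}{2}\leq\Lambda\sqrt\eta$. It follows that
$$
\norm{\cU_mh}{2}\leq\opnorm{\cS}{2}\,\norm{\cP_mh}{2}+\Lambda\sqrt\eta\,\norm{h}{2}.
$$
By orthogonality,
$$
\norm{\cU h}{2}^2\leq2\,\bigl(\opnorm{\cS}{2}^2+N\Lambda^2\eta\bigr)\,\norm{h}{2}^2\leq C\,\norm{h}{2}^2.
$$

On the other hand, $\cU1(z)=\Lambda\,(n(z)-N\eta)$, where $n(z)$ is the number of coordinates of $z$ equal to $y_*$. The set where $n\geq1$ has measure
$$
1-(1-\eta)^N\geq N\eta/2\geq1/(4\Lambda^2),
$$
and there $\cU1\geq\Lambda/2$. Hence $\opnorm{\cU}{q}\geq\Lambda^{1-2/q}/4$ for $2<q\leq\infty$. This tends to infinity with $\ell$.

For each large $\ell$, place two translated copies of $Y^N$, with their product measures, in the intervals $[4\ell,4\ell+1]$ and $[4\ell+2,4\ell+3]$. Denote by $(X,\mu)$ the union of all these copies. Let $\cT$ act as $\cU$ on the first copy of each pair and as $\cU^t$ on the second. Then $\cT$ is bounded on $L^2(\mu)$ and on no other $L^p(\mu)$. By Marcinkiewicz interpolation, it is not of weak type $(1,1)$.

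If $z$ and $z'$ lie in different copies, then $|z-z'|\geq1$. Every $x$ in either of these two copies then satisfies $|x-z|\leq2|z-z'|$. Equality can hold only if $x$ is at distance $1$ from $z'$, which is excluded because each copy has diameter less than $1$. So such pairs contribute nothing to $H(\cT)$ and $H(\cT^t)$, and (i) follows from Lemmas~\ref{l: block} and \ref{l: tensor}.
\end{proof}

\begin{thebibliography}{DLMV}

\bibitem[BHV]{BHV} R. Ba\~nuelos, M. Hormozi and A. Volberg, The Br\'ezis--Strauss decomposition and its applications, {\tt arXiv:2612.06870}.

\bibitem[BdHV]{BHVa} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem[BCP]{BCP} A. Benedek, A.P. Calder\'on and R. Panzone, Convolution operators on Banach space valued functions, \emph{Proc. Nat. Acad. Sci. U.S.A.} \textbf{48} (1962), 356--365.

\bibitem[BL]{BL} M. Bernardelli and J. Liu, Calder\'on--Zygmund theory and endpoint results for Riesz transforms on Damek--Ricci spaces, {\tt arXiv:2611.36081}.

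\bibitem[CMM]{CMM} A. Carbonaro, G. Mauceri and S. Meda, Comparison of spaces of Hardy type for the Ornstein--Uhlenbeck operator, \emph{Potential Anal.} \textbf{33} (2010), 85--105; {\tt arXiv:0906.3785}.

\bibitem[CW]{CW} R.R. Coifman and G. Weiss, \emph{Analyse harmonique non-commutative sur certains espaces homog\`enes}, Lecture Notes in Mathematics \textbf{242}, Springer, 1971.

\bibitem[CS]{CS} T. Coulhon and L. Saloff-Coste, Isop\'erim\'etrie pour les groupes et les vari\'et\'es, \emph{Rev. Mat. Iberoamericana} \textbf{9} (1993), 293--314.

\bibitem[DLMV]{DLMV} F. De Mari, M. Levi, M. Monti and M. Vallarino, Calder\'on--Zygmund theory on some Lie groups of exponential growth, {\tt arXiv:2311.01824}.

\bibitem[FR]{FR} E. Fern\'andez and L. Roncal, A decomposition of Calder\'on--Zygmund type and some observations on differentiation of integrals on the infinite-dimensional torus, {\tt arXiv:2001.01499}.

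\bibitem[Gu]{Gu} R.F. Gundy, A decomposition for $L^1$-bounded martingales, \emph{Ann. Math. Statist.} \textbf{39} (1968), 134--138.

\bibitem[He]{He} W. Hebisch, Calder\'on Zygmund decompositions on amenable groups, {\tt arXiv:1810.03566}.

\bibitem[HS]{HS} W. Hebisch and T. Steger, Multipliers and singular integrals on exponential growth groups, \emph{Math. Z.} \textbf{245} (2003), 37--61.

\bibitem[Ho]{Ho} L. H\"ormander, Estimates for translation invariant operators in $L^p$ spaces, \emph{Acta Math.} \textbf{104} (1960), 93--140.

\bibitem[J]{J} P. Janakiraman, Weak-type estimates for singular integrals and the Riesz transform, \emph{Indiana Univ. Math. J.} \textbf{53} (2004), 533--555.

\bibitem[KV]{KV} A. Kor\'anyi and S. V\'agi, Singular integrals on homogeneous spaces and some problems of classical analysis, \emph{Ann. Scuola Norm. Sup. Pisa} \textbf{25} (1971), 575--648.

\bibitem[KRR]{KRR} D. Kosz, G. Rey and L. Roncal, Weak-type maximal function estimates on the infinite-dimensional torus, {\tt arXiv:2211.11641}.

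\bibitem[L]{L} E. Lindenstrauss, Pointwise theorems for amenable groups, \emph{Invent. Math.} \textbf{146} (2001), 259--295.

\bibitem[LMP]{LMP} L.D. L\'opez-S\'anchez, J.M. Martell and J. Parcet, Dyadic harmonic analysis beyond doubling measures, \emph{Adv. Math.} \textbf{267} (2014), 44--93.

\bibitem[MOV]{MOV} A. Martini, A. Ottazzi and M. Vallarino, Spectral multipliers for sub-Laplacians on solvable extensions of stratified groups, \emph{J. Anal. Math.} \textbf{136} (2018), 357--397.

\bibitem[NTV]{NTV} F. Nazarov, S. Treil and A. Volberg, Weak type estimates and Cotlar inequalities for Calder\'on--Zygmund operators on nonhomogeneous spaces, \emph{Internat. Math. Res. Notices} (1998), no.~9, 463--487.

\bibitem[OSS]{OSS} Y. Ouyang, D. Spector and C.B. Stockdale, A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\BR^n$, {\tt arXiv:2608.18068}.

\bibitem[Ro]{Ro} G.-C. Rota, An ``Alternierende Verfahren'' for general positive operators, \emph{Bull. Amer. Math. Soc.} \textbf{68} (1962), 95--102.

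\bibitem[St]{St} E.M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem[To]{To} X. Tolsa, A proof of the weak $(1,1)$ inequality for singular integrals with non doubling measures based on a Calder\'on--Zygmund decomposition, \emph{Publ. Mat.} \textbf{45} (2001), 163--174.

\bibitem[V]{V} M. Vallarino, Spectral multipliers on Damek--Ricci spaces, \emph{J. Lie Theory} \textbf{17} (2007), 163--189.

\end{thebibliography}

\end{document}
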